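\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=cyan]{hyperref}

\title{Borel reduced powers with only trivial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\defeq}{\coloneqq}
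\newcommand{\Pow}{\mathcal P(\omega)}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\frechet}{\mathrm{Fin}^\ast}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\BB}{\mathbb B}
\newcommand{\cont}{\mathfrak c}
\newcommand{\rest}{\mathord{\upharpoonright}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\maketitle

\begin{abstract}
We construct a proper $F_{\sigma\delta}$ ideal $\cI$ on $\omega$, containing the finite sets, such that every automorphism of $\Pow/\cI$ has a continuous lifting. The proof takes place in ZFC, so it refutes the conjecture that the Continuum Hypothesis provides every Borel quotient of $\Pow$ with a topologically nontrivial automorphism. Using continuous Palyutin formulas, we then obtain Borel liftings for the automorphisms of the corresponding reduced powers of compact structures such as finite fields, compact simple groups and unit balls of matrix algebras. Under the Continuum Hypothesis, compactness is necessary.
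\end{abstract}

\section*{Introduction}

A reduced power of a separable structure by a filter on $\omega$ is a quotient of a Polish space of sequences. One can therefore ask whether its automorphisms are \emph{topologically trivial}, that is, induced by Borel maps on sequences. The basic examples are the reduced powers of the two-element Boolean algebra, which are the quotients $\Pow/\cJ$ by ideals. Rudin showed that under the Continuum Hypothesis (CH) the algebra $\Pow/\Fin$ has $2^{\cont}$ automorphisms \cite{Rudin}, which is more than there are Borel maps. Shelah showed that, consistently, all its automorphisms are trivial \cite{Shelah}, and Farah and Shelah obtained a model in which all isomorphisms between quotients by Borel ideals have continuous liftings \cite{FStrivial}.

Rudin's theorem was extended to $F_\sigma$ ideals by Just and Krawczyk \cite{JK}, and to layered ideals by Farah \cite{FarahHowMany}. The quotients by these ideals are countably saturated. The same holds, in the sense of continuous logic, for generalised density ideals, whose quotients are metric reduced products \cite{FScontinuous}. In their survey, Farah, Ghasemi, Vaccaro and Vignati list the general statement as open. It is the first half of \cite[Conjecture 3.1]{FGVV}, the second half being about forcing axioms.

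\begin{conjecture*}
Assume CH, and let $\cJ_1$ and $\cJ_2$ be Borel ideals. If $\Pow/\cJ_1$ and $\Pow/\cJ_2$ are isomorphic, then some isomorphism between them is not topologically trivial.
\end{conjecture*}

Some limits on the effect of CH were already known. Farah and Solecki \cite{FarahSolecki} and Oliver \cite{Oliver} distinguished Borel quotients of $\Pow$ in ZFC, the latter obtaining $\cont$ isomorphism types. Outside Boolean algebras, Truss proved in ZFC that all automorphisms of the quotient of $S_\infty$ by the finitely supported permutations have continuous liftings \cite{Truss}. To our knowledge, no atomless Borel quotient of $\Pow$ was known to have this property in ZFC. We construct one.

We phrase the construction in terms of \emph{Palyutin formulas}, whose truth passes in both directions between a reduced product and its factors. They are due to Palyutin \cite{Palyutin} in classical logic and to Fronteau \cite{Fronteau} in continuous logic, and we recall them in Section~\ref{sec:palyutin}. In Section~\ref{sec:ideal} we write down countably many theories made of $\forall\exists$ Palyutin sentences. A set is declared positive when some reduced product of its finite subsets satisfies one of them. This condition can be read on the finite factors, which shows that the resulting ideal is Borel, and so is the property of a sequence to have infimum zero in the quotient.

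The theories are chosen so that every $A \subseteq \omega$ is given, in the completion of the quotient, by an explicit term
\[
[A] = \bigvee_{j} \Big( \bigwedge_m [U_j(A \rest m)] \wedge \neg \bigvee_t \bigwedge_m [V_j(t0^m)] \Big)
\]
in countably many fixed sets $U_j(t)$ and $V_j(t)$. An automorphism is then determined by its values on these sets, and its graph turns out to be analytic. This gives our main result, proved in Section~\ref{sec:boolean}.

\begin{theorem*}
There is a proper $F_{\sigma\delta}$ ideal $\cI$ on $\omega$, containing the finite sets, such that every automorphism of $\Pow/\cI$ has a continuous lifting. In particular, $\Pow/\cI$ has at most $\cont$ automorphisms, and the conjecture above is false.
\end{theorem*}

By the result of Just and Krawczyk, $F_{\sigma\delta}$ cannot be improved to $F_\sigma$. The displayed term is in the spirit of Solovay's proof that collapsing algebras are countably generated \cite{Solovay}; Borel quotients which are not proper as forcing notions appear in work of Hru\v s\'ak and Zapletal \cite{HZ}. Our proof that $\cI$ is an ideal imitates the usual one for nowhere dense sets.

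In Section~\ref{sec:metric} we turn to other reduced powers by the filter $F$ dual to $\cI$. We call a metric structure with at least two elements \emph{disjunctive} if the relation ``$x = y$ or $z = w$'' is the zero set of a nonnegative continuous Palyutin formula. For compact structures, Fronteau's preservation result then allows us to recover $\Pow/\cI$ from the reduced power. This is a metric variant of the recognition of coordinates introduced by De Bondt, Farah and Vignati \cite{DFV}, which was related to classical Palyutin formulas by Farah, Gannon and Touchard \cite{FGT}.

\begin{theorem*}
Assume CH, and let $M$ be a separable disjunctive structure in a countable signature. The following are equivalent:
\begin{enumerate}[(i)]
\item $M$ is compact;
\item every automorphism of $M^F$ has a Borel lifting;
\item $M^G$ has fewer than $2^{\cont}$ automorphisms for some proper filter $G$ on $\omega$ containing the cofinite sets.
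\end{enumerate}
The implication from (i) to (ii) holds without CH.
\end{theorem*}

We do not know whether the automorphisms of $\Pow/\cI$ can be lifted to Boolean homomorphisms, and we say nothing about the half of the conjecture which concerns forcing axioms.

\section*{Notations}

We work in ZFC and write $\cont = 2^{\aleph_0}$. Ideals are proper ideals on $\omega$ containing the finite sets, and filters are their duals. The Fr\'echet filter is denoted by $\frechet$. The class of $X \subseteq \omega$ modulo an ideal is written $[X]$. If $\Phi$ is defined on a quotient of $\Pow$, we abbreviate $\Phi([X])$ to $\Phi(X)$. A \emph{lifting} of a map between two quotients is a map between the sets of representatives which induces it.

We identify $\Pow$ with the Cantor space $2^\omega$. A \emph{word} is a finite binary sequence. We write $t \sqsubseteq x$ when the word $t$ is an initial segment of $x$, where $x$ is a word or a subset of $\omega$. The initial segment of length $m$ of $A \subseteq \omega$ is $A \rest m$, and $t0^m$ is the word $t$ followed by $m$ zeros.

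In a Boolean algebra, $\bigwedge_m x_m = 0$ means that the $x_m$ have no nonzero common lower bound. A set is \emph{predense} if its supremum is $1$, that is, if no nonzero element is disjoint from all its members. A homomorphism is \emph{complete} if it preserves all the suprema and infima which exist in its domain. Every isomorphism is complete.

\tableofcontents

\section{Reduced products and Palyutin formulas}
\label{sec:palyutin}

We use the framework of \cite{BBHU}, with real-valued formulas. In particular, metric structures are bounded and complete. Given a filter $G$ and a bounded real sequence $(r_i)$, put
\[
\limsup_{i \to G} r_i \defeq \inf_{Y \in G} \sup_{i \in Y} r_i ~.
\]
This is also the maximum of $\lim_{i \to p} r_i$ over the ultrafilters $p \supseteq G$.

The reduced product $\prod_i M_i / G$ of a sequence of metric structures \cite{Lopes} is the metric quotient of $\prod_i M_i$ for the pseudometric $\limsup_{i \to G} d(a_i,b_i)$. Functions are interpreted coordinatewise, and predicates by the $\limsup$ along $G$. When all the factors are equal to $M$, we write $M^G$. For discrete structures, with $0$ standing for truth, this is the classical construction.

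\begin{definition}[\cite{Palyutin, Fronteau}]
\emph{Classical Palyutin formulas} are obtained from atomic formulas by means of $\wedge$, $\exists$, $\forall$ and the operation sending $(\phi,\psi)$ to $(\exists x \, \phi) \wedge \forall x \, (\phi \to \psi)$.

\emph{Continuous Palyutin formulas} are obtained from atomic formulas by means of $\max$, $\inf$, $\sup$, nondecreasing unary connectives, and the operations
\[
(\phi,\psi) \mapsto \max\Big( \inf_x \phi, \ \sup_x \min(h(\phi), r, \psi) \Big) ~,
\]
where $h$ is a nonincreasing unary connective and $h(r) = r$.
\end{definition}

\begin{fact}\label{fact:bipreservation}
Let $N = \prod_i M_i / G$, and let $a$ be a tuple in $N$ represented by $(a_i)_{i<\omega}$.
\begin{enumerate}[(a)]
\item \textup{(\cite{Palyutin})} In classical logic, a Palyutin formula $\phi$ holds of $a$ in $N$ if and only if $\{i : M_i \models \phi(a_i)\} \in G$.
\item \textup{(\cite[Proposition 3.3]{Fronteau})} In continuous logic, every Palyutin formula $\phi$ satisfies $\phi^N(a) = \limsup_{i \to G} \phi^{M_i}(a_i)$.
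\end{enumerate}
\end{fact}

The number of sorts plays no role in this fact, and we will apply (a) to structures with two sorts.

\section{Construction of the ideal}
\label{sec:ideal}

Fix a bijection between $\omega$ and the set of pairs of square binary matrices of equal size. Suppose that $n$ corresponds to two matrices of size $\ell$. For $j < \ell$, let the words $u_j(n)$ and $v_j(n)$ be their rows of index $j$. For $j \geq \ell$, let both words be empty.

\begin{notation}
For $j < \omega$, a word $t$ and a set $A \subseteq \omega$, we put
\begin{align*}
U_j(t) &\defeq \{n : t \sqsubseteq u_j(n)\} ~, & B_j(A) &\defeq \{n : u_j(n) \sqsubseteq A\} ~,\\
V_j(t) &\defeq \{n : t \sqsubseteq v_j(n)\} ~, & D_j(A) &\defeq A \cap B_j(A) ~.
\end{align*}
\end{notation}

Note that $A$ has two roles in $D_j(A)$: it is a set of points, and it is a binary sequence which these points approximate. There are finitely many matrices of each size, so
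\begin{equation}\label{eq:branch}
B_j(A) \setminus U_j(A \rest m) \text{ is finite for all $j$, $A$ and $m$.}
\end{equation}

\begin{definition}
A \emph{stem} is a triple $\sigma = (k, S, (s_j)_{j<k})$, where $k < \omega$, $S \subseteq \{0,\dots,k-1\}$ and the $s_j$ are words. A \emph{$\sigma$-cell} is a set of the form
\begin{equation}\label{eq:cell}
\Big( \bigcap_{j < l} V_j(t_j) \cap \bigcap_{k \leq j < l} B_j(A_j) \Big) \setminus \big( E \cup D_{j_1}(C_1) \cup \dots \cup D_{j_r}(C_r) \big) ~,
\end{equation}
where:
\begin{itemize}
\item $l \geq k$, and $t_0,\dots,t_{l-1}$ are words with $s_j \sqsubseteq t_j$ for every $j < k$;
\item for every $j \in S$, the word $t_j$ is of the form $s_j 0^m$;
\item $E \subseteq \omega$ is finite, $r \geq 0$, and $j_1,\dots,j_r \in S$, with repetitions allowed;
\item the $A_j$ and the $C_i$ are arbitrary subsets of $\omega$.
\end{itemize}
An empty intersection is understood to be $\omega$. We call the sets $A_j$ and $C_i$ the \emph{parameters} of the cell, and the remaining data its \emph{shape}.
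\end{definition}

There are countably many stems, and countably many shapes for each stem.

To a nonempty $X \subseteq \omega$ we associate a classical structure $M_X$ with two sorts, a sort of points $X$ and a sort of sets $\Pow$. It has one relation symbol for each of the relations
\[
x \in V_j(t) ~, \qquad x \notin E ~, \qquad x \in B_j(A) ~, \qquad x \notin D_j(A) ~,
\]
where $x$ is a point variable, $A$ is a set variable, and $j$, $t$ and the finite set $E$ are fixed. For a given shape, membership in \eqref{eq:cell} is a conjunction of atomic formulas. Hence the statement ``for all parameters, some point belongs to the cell of this shape'' is a Palyutin sentence. Let $T_\sigma$ be the countable theory made of these sentences, for all the shapes of $\sigma$-cells. Observe that if one of them holds in $M_X$ and $X \subseteq Y$, then it holds in $M_Y$.

\begin{definition}
A set $X \subseteq \omega$ is \emph{$\sigma$-large} if it has nonempty finite subsets $Y_i$, for $i<\omega$, such that $\prod_i M_{Y_i} / \frechet \models T_\sigma$. We denote by $\cI$ the family of sets which are not $\sigma$-large for any stem $\sigma$.
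\end{definition}

\begin{proposition}\label{prop:large}
Let $X \subseteq \omega$ and let $\sigma$ be a stem. The following are equivalent:
\begin{enumerate}[(i)]
\item $X$ is $\sigma$-large;
\item each sentence of $T_\sigma$ holds in $M_Y$ for some nonempty finite $Y \subseteq X$;
\item $X$ meets every $\sigma$-cell.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (i). By Fact~\ref{fact:bipreservation}, each sentence of $T_\sigma$ holds in all but finitely many factors of the reduced product, which gives (ii).

Assume (ii), and enumerate $T_\sigma$. Taking finite unions, we find nonempty finite sets $Y_i \subseteq X$ such that $M_{Y_i}$ satisfies the first $i$ sentences. The other direction of Fact~\ref{fact:bipreservation} gives (i). Statement (iii) follows from (ii) by the definition of $T_\sigma$.

Assume (iii), and fix a shape. Whether a given $n$ belongs to \eqref{eq:cell} depends on finitely many bits of each parameter. Thus the tuples of parameters for which $n$ belongs to the cell form a clopen subset of a finite power of $\Pow$. As $n$ ranges over $X$, these clopen sets cover that power. By compactness, finitely many of them do, which gives (ii).
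\end{proof}

We will move freely between these three conditions. Clearly, a superset of a $\sigma$-large set is $\sigma$-large.

\begin{lemma}\label{lemma:remove}
If $X$ is $\sigma$-large and $W \in \cI$, then $X \setminus W$ is $\sigma$-large.
\end{lemma}

\begin{proof}
Write $\sigma = (k,S,(s_j)_{j<k})$, and let $P$ be a $\sigma$-cell, written as in \eqref{eq:cell}. Consider the stem $\tau \defeq (l, S, (t_j)_{j<l})$. Since $W$ is not $\tau$-large, it is disjoint from some $\tau$-cell $P'$. Let $t'_j$, for $j < l'$, be the words of $P'$.

We claim that $P \cap P'$ is a $\sigma$-cell. For $j < l$ we have $t_j \sqsubseteq t'_j$, so $V_j(t'_j) \subseteq V_j(t_j)$. For $j \in S$, the word $t'_j$ is obtained from $t_j$, and hence from $s_j$, by adding zeros. The sets $B_j(A_j)$ occur in $P$ for $k \leq j < l$ and in $P'$ for $l \leq j < l'$, so each index from $k$ to $l'-1$ is used exactly once. Finally, the sets removed in $P$ and in $P'$ are of the same kind, as $S$ has not changed. This proves the claim.

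Hence $X$ meets $P \cap P'$, and so $X \setminus W$ meets $P$.
\end{proof}

\begin{corollary}\label{cor:ideal}
The family $\cI$ is a proper $F_{\sigma\delta}$ ideal containing the finite sets.
\end{corollary}

\begin{proof}
It is closed under subsets. If $W, W' \in \cI$ and $W \cup W'$ were $\sigma$-large, then $W'$ would be $\sigma$-large by Lemma~\ref{lemma:remove}. Thus $\cI$ is closed under finite unions. For every $\sigma$, any finite set $E$ is disjoint from some $\sigma$-cell, so $E \in \cI$.

Consider a cell for the stem with $k = 0$. For all large $\ell$, there is a pair of matrices of size $\ell$ whose rows satisfy $u_j = A_j \rest \ell$ and $t_j \sqsubseteq v_j$ for every $j < l$. The cell is therefore nonempty, and $\omega \notin \cI$.

By Proposition~\ref{prop:large}(ii), the $\sigma$-large sets form a $G_\delta$ subset of $\Pow$. There are countably many stems, so $\cI$ is $F_{\sigma\delta}$.
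\end{proof}

From now on we write $\BB \defeq \Pow/\cI$.

\begin{lemma}\label{lemma:lower bound}
Let $X_0 \supseteq X_1 \supseteq \cdots$ be subsets of $\omega$. The following are equivalent:
\begin{enumerate}[(i)]
\item the classes $[X_m]$ have a nonzero common lower bound in $\BB$;
\item there is a stem $\sigma$ such that every $X_m$ is $\sigma$-large.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (i). Let $[Y]$ be such a bound, and choose $\sigma$ such that $Y$ is $\sigma$-large. Since $Y \setminus X_m \in \cI$, Lemma~\ref{lemma:remove} shows that $Y \cap X_m$ is $\sigma$-large, and hence so is $X_m$.

Assume (ii), and enumerate $T_\sigma$. Choose a nonempty finite $Y_i \subseteq X_i$ such that $M_{Y_i}$ satisfies the first $i$ sentences. Then $\prod_i M_{Y_i}/\frechet \models T_\sigma$ by Fact~\ref{fact:bipreservation}, so $Y \defeq \bigcup_i Y_i$ is $\sigma$-large. Each $Y \setminus X_m$ is finite, and (i) follows.
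\end{proof}

\begin{definition}
An ideal $\cJ$ \emph{has Borel infima} if the sequences $(X_m)$ such that $\bigwedge_m [X_m] = 0$ in $\Pow/\cJ$ form a Borel subset of $\Pow^\omega$.
\end{definition}

Looking at constant sequences, we see that such an ideal is Borel.

\begin{corollary}\label{cor:infima}
The ideal $\cI$ has Borel infima.
\end{corollary}

\begin{proof}
By Lemma~\ref{lemma:lower bound}, we have $\bigwedge_m [X_m] = 0$ if and only if for every stem $\sigma$ there is $m$ such that $X_0 \cap \dots \cap X_m$ is not $\sigma$-large. Both quantifiers range over countable sets, and being $\sigma$-large is a $G_\delta$ condition.
\end{proof}

\section{The Boolean case}
\label{sec:boolean}

The next three lemmas amount to the identity displayed in the introduction. The first one recovers $A$ from the sets $D_j(A)$.

\begin{lemma}\label{lemma:supremum}
Let $X \notin \cI$. Then $X$ is large for stems with arbitrarily large first entry $k$, and for every $A \subseteq \omega$ there is $j$ such that $X \cap B_j(A) \notin \cI$. Consequently, $[A] = \bigvee_j [D_j(A)]$ in $\BB$ for every $A \subseteq \omega$.
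\end{lemma}

\begin{proof}
Suppose that $X$ is $\sigma$-large, where $\sigma = (k,S,(s_j)_{j<k})$. Let $s_k$ be the empty word and put $\sigma^+ \defeq (k+1,S,(s_j)_{j \leq k})$. The intersection of a $\sigma^+$-cell with $B_k(A)$ is a $\sigma$-cell, so $X \cap B_k(A)$ is $\sigma^+$-large. In particular $X$ is $\sigma^+$-large, and we can iterate.

We have shown that $\{[B_j(A)] : j < \omega\}$ is predense. Taking meets with $[A]$ gives the last assertion.
\end{proof}

The other two lemmas single out $D_j(A)$ by means of the sets $U_j(t)$ and $V_j(t)$. They explain the role of $S$ in a stem: the words $v_j(n)$ may converge to $s_j000\dots$ along a positive set, but only if this set escapes every $D_j(C)$.

\begin{lemma}\label{lemma:inside}
For all $j < \omega$, $A \subseteq \omega$ and every word $t$, we have $\bigwedge_m [D_j(A) \cap V_j(t0^m)] = 0$.
\end{lemma}

\begin{proof}
Suppose that $[X]$ is a nonzero lower bound. By Lemma~\ref{lemma:supremum}, $X$ is large for a stem $\sigma = (k,S,(s_i)_{i<k})$ with $j < k$. By Lemma~\ref{lemma:remove}, the set $D_j(A) \cap V_j(t0^m)$ is $\sigma$-large for every $m$.

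If $j \in S$, then some $\sigma$-cell is disjoint from $D_j(A)$, a contradiction. If $j \notin S$, choose a word $t_j$ which extends $s_j$ and is not an initial segment of $t000\dots$. Some $\sigma$-cell is contained in $V_j(t_j)$, and this set is disjoint from $V_j(t0^m)$ for large $m$. This is again a contradiction.
\end{proof}

\begin{lemma}\label{lemma:outside}
Fix $j < \omega$ and $A \subseteq \omega$. The following elements form together a predense subset of $\BB$:
\begin{enumerate}[(a)]
\item the class $[D_j(A)]$;
\item the classes $[\omega \setminus U_j(A \rest m)]$, for $m < \omega$;
\item the elements $y$ for which there is a word $t$ such that $y \leq [V_j(t0^m)]$ for every $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $[X]$ be nonzero and disjoint from the elements in (a) and (b). We look for a nonzero element of type (c) below $[X]$. We may assume that $X \cap D_j(A) = \emptyset$. Choose a stem $\sigma = (k,S,(s_i)_{i<k})$ with $j<k$ such that $X$ is $\sigma$-large. Since $X \setminus U_j(A \rest m) \in \cI$, Lemma~\ref{lemma:remove} shows that $X \cap U_j(A \rest m)$ is $\sigma$-large for every $m$.

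We claim that $X$ is large for the stem $\tau \defeq (k, S \cup \{j\}, (s_i)_{i<k})$. Every $\tau$-cell can be written as
\[
P \setminus \big(D_j(C_1) \cup \dots \cup D_j(C_r)\big) ~,
\]
where $P$ is a $\sigma$-cell. Choose $m$ such that $C_i \rest m \neq A \rest m$ whenever $C_i \neq A$, and pick
\[
n \in X \cap U_j(A \rest m) \cap P ~.
\]
If $C_i = A$, then $n \notin D_j(C_i)$ because $n \in X$. If $C_i \neq A$, then $u_j(n)$ extends $A \rest m$, so it is not an initial segment of $C_i$, and again $n \notin D_j(C_i)$. Thus $n$ belongs to the given $\tau$-cell, and the claim is proved.

The intersection of a $\tau$-cell with $V_j(s_j0^m)$ is a $\tau$-cell. Hence $X \cap V_j(s_j0^m)$ is $\tau$-large for every $m$. By Lemma~\ref{lemma:lower bound}, the classes of these sets have a nonzero lower bound, which is the required element.
\end{proof}

\begin{proposition}\label{prop:definition}
Let $\Phi$ be a complete homomorphism from $\BB$ to a Boolean algebra $\BB'$. Let $j < \omega$, $A \subseteq \omega$ and $w \in \BB'$. The following are equivalent:
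\begin{enumerate}[(i)]
\item $w \leq \Phi(D_j(A))$;
\item $w \leq \Phi(U_j(A \rest m))$ for every $m$, and $\bigwedge_m \big( w \wedge \Phi(V_j(t0^m)) \big) = 0$ for every word $t$.
\end{enumerate}
In particular, $\Phi$ is determined by its values on the countably many sets $U_j(t)$ and $V_j(t)$.
\end{proposition}

\begin{proof}
Assume (i). The first half of (ii) follows from \eqref{eq:branch}. The second half follows from Lemma~\ref{lemma:inside}, since $\Phi$ preserves infima.

Assume (ii), and consider the predense set of Lemma~\ref{lemma:outside}. Its image under $\Phi$ is predense in $\BB'$. By the first half of (ii), $w$ is disjoint from the images of the elements of type (b). If $y$ is of type (c), as witnessed by $t$, then $w \wedge \Phi(y)$ lies below every $w \wedge \Phi(V_j(t0^m))$, so it is zero. Therefore $w \wedge \neg\Phi(D_j(A))$ is disjoint from every member of a predense set, and (i) follows.

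The equivalence shows that the values on the sets $U_j(t)$ and $V_j(t)$ determine each $\Phi(D_j(A))$. By Lemma~\ref{lemma:supremum}, they also determine $\Phi(A) = \bigvee_j \Phi(D_j(A))$.
\end{proof}

This already bounds the number of automorphisms of $\BB$ by $\cont$. To obtain liftings we use two classical results.

\begin{fact}\label{fact:dst}
\begin{enumerate}[(a)]
\item \textup{(Jankov--von Neumann; \cite[18.1 and 21.6]{Kechris})} An analytic subset of $\Pow^2$ whose first projection is $\Pow$ contains the graph of a Baire measurable map $\Pow \to \Pow$. Such a map has a continuous restriction to some comeagre set \textup{\cite[8.38]{Kechris}}.
\item \textup{(\cite[Theorem 5.2]{Blass})} If $\mathcal G \subseteq \Pow$ is comeagre, there are a set $W \subseteq \omega$ and a partition of $\omega$ into finite intervals such that every set which agrees with $W$ on infinitely many of these intervals belongs to $\mathcal G$.
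\end{enumerate}
\end{fact}

The next lemma is well known (see \cite[Chapter 1]{FarahAQ}). We include its short proof.

\begin{lemma}\label{lemma:lifting}
Let $\Phi$ be a homomorphism between two quotients of $\Pow$. If the set $\{(A,Z) : \Phi(A) = [Z]\}$ is analytic, then $\Phi$ has a continuous lifting.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:dst}(a), $\Phi$ has a lifting $\Theta$ whose restriction to a comeagre set $\mathcal G$ is continuous. Take $W$ and the intervals given by Fact~\ref{fact:dst}(b), and let $H$ be the union of the intervals of even index. For every $A$, the sets $A' \defeq (A \cap H) \cup (W \setminus H)$ and $A'' \defeq (A \setminus H) \cup (W \cap H)$ belong to $\mathcal G$. Hence the map
\[
A \mapsto \big(\Theta(A') \cap \Theta(H)\big) \cup \big(\Theta(A'') \setminus \Theta(H)\big)
\]
is continuous. It lifts $\Phi$ because $A = (A' \cap H) \cup (A'' \setminus H)$.
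\end{proof}

\begin{theorem}\label{thm:complete}
Let $\cJ$ be an ideal with Borel infima. Then every complete homomorphism $\Phi : \Pow/\cI \to \Pow/\cJ$ has a continuous lifting.
\end{theorem}

\begin{proof}
Choose representatives $U'_j(t)$ of $\Phi(U_j(t))$ and $V'_j(t)$ of $\Phi(V_j(t))$. Put
\[
R_j \defeq \{(A,W) \in \Pow^2 : [W] \leq \Phi(D_j(A))\} ~.
\]
By Proposition~\ref{prop:definition}, the pair $(A,W)$ belongs to $R_j$ if and only if for every word $t$,
\[
\big( t \sqsubseteq A \implies W \setminus U'_j(t) \in \cJ \big) \quad \text{and} \quad \bigwedge_m [W \cap V'_j(t0^m)] = 0 ~.
\]
Since $\cJ$ has Borel infima, $R_j$ is Borel.

We claim that $\Phi(A) = [Z]$ if and only if there are sequences $(W_j)$ and $(W'_j)$ of subsets of $\omega$ such that:
\begin{enumerate}[(1)]
\item $W_j \subseteq Z$ and $(A,W_j) \in R_j$ for every $j$;
\item $W'_j \subseteq \omega \setminus Z$ and $(\omega \setminus A, W'_j) \in R_j$ for every $j$;
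\item $\bigwedge_j [\omega \setminus (W_j \cup W'_j)] = 0$ in $\Pow/\cJ$.
\end{enumerate}
Suppose that $\Phi(A) = [Z]$. We can then choose representatives $W_j \subseteq Z$ of $\Phi(D_j(A))$ and $W'_j \subseteq \omega \setminus Z$ of $\Phi(D_j(\omega \setminus A))$. They satisfy (1) and (2). By Lemma~\ref{lemma:supremum} and the completeness of $\Phi$, their classes form a predense set, which is (3).

Conversely, suppose that such sequences exist. By (1), $[W_j]$ lies below both $[Z]$ and $\Phi(A)$. By (2), $[W'_j]$ is disjoint from both. The symmetric difference of $[Z]$ and $\Phi(A)$ is thus disjoint from every $[W_j \cup W'_j]$, so it is zero by (3). This proves the claim.

Conditions (1), (2) and (3) are Borel in $A$, $Z$ and the two sequences. The set $\{(A,Z) : \Phi(A) = [Z]\}$ is therefore analytic, and Lemma~\ref{lemma:lifting} applies.
\end{proof}

Together with Corollary~\ref{cor:ideal}, the following gives the first theorem of the introduction.

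\begin{corollary}\label{cor:main}
Every automorphism of $\Pow/\cI$ has a continuous lifting.
\end{corollary}

\begin{proof}
Automorphisms are complete, and $\cI$ has Borel infima by Corollary~\ref{cor:infima}. Apply Theorem~\ref{thm:complete} with $\cJ = \cI$.
\end{proof}

No hypothesis beyond ZFC was used. The conclusion therefore holds under CH, and the conjecture fails for $\cJ_1 = \cJ_2 = \cI$.

\section{The metric case}
\label{sec:metric}

In this section, structures are metric structures in a countable signature, and $F$ is the filter dual to $\cI$. If $M$ is separable, we give $M^\omega$ the product topology, which is Polish.

\begin{definition}
A structure $M$ with at least two elements is \emph{disjunctive} if there is a continuous Palyutin formula $\theta(x,y,z,w)$ such that $\theta^M$ is nonnegative and vanishes exactly when $x = y$ or $z = w$.
\end{definition}

\begin{remark}
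The following structures are disjunctive.
\begin{itemize}
\item Any field with the discrete metric, by the formula $d((x-y)(z-w),0)$.
\item The unit ball of $M_k(\mathbb C)$, in a signature containing $0$, the product and $\frac{x-y}{2}$. One can take $\sup_g d\big(\frac{x-y}{2} \, g \, \frac{z-w}{2}, 0\big)$.
\item Any nonabelian compact group with a bi-invariant metric and no nontrivial proper closed normal subgroup, for instance $A_5$ or $\mathrm{SO}(3)$. One can take $\sup_g d([xy^{-1}, g z w^{-1} g^{-1}], 1)$. Indeed, if $z \neq w$, then the conjugates of $zw^{-1}$ generate a dense subgroup, whose centraliser is trivial.
\end{itemize}
\end{remark}

Let $M$ be compact and let $G$ be a filter, with dual ideal $\cJ$. Denote by $K$ the compact space of ultrafilters containing $G$. We identify $\Pow/\cJ$ with the algebra of clopen subsets of $K$. An element $a \in M^G$, represented by $(a_n)$, defines a continuous map $K \to M$ by $a(p) \defeq \lim_{n \to p} a_n$. By Fact~\ref{fact:bipreservation}(b), for every continuous Palyutin formula $\phi$ and every tuple $a$ in $M^G$,
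\begin{equation}\label{eq:max}
\phi^{M^G}(a) = \max_{p \in K} \phi^M(a(p)) ~.
\end{equation}
This applies to the distance, so we may regard $M^G$ as a set of continuous maps $K \to M$ with the uniform metric. It contains the constant maps, which we identify with the elements of $M$, and it is closed under gluing along clopen sets. For $X \subseteq K$ clopen, we put $d_X(a,b) \defeq \max_{p \in X} d(a(p),b(p))$, with $d_\emptyset = 0$.

\begin{lemma}\label{lemma:coordinates}
Let $M$ be compact and disjunctive, and let $\Psi$ be an automorphism of $M^G$. There is an automorphism $\Phi$ of $\Pow/\cJ$ such that $d_{\Phi(X)}(\Psi a, \Psi b) = d_X(a,b)$ for every clopen $X \subseteq K$ and all $a,b \in M^G$.
\end{lemma}

\begin{proof}
Let $\theta$ witness that $M$ is disjunctive. For $a,b \in M^G$, consider the open set $\supp(a,b) \defeq \{p \in K : a(p) \neq b(p)\}$. By \eqref{eq:max}, we have $\theta^{M^G}(a,b,a',b') = 0$ if and only if $\supp(a,b)$ and $\supp(a',b')$ are disjoint. Hence $\Psi$ and $\Psi^{-1}$ preserve the disjointness of supports.

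Fix $x \neq y$ in $M$ and put $\delta \defeq d(x,y)$. For $X$ clopen, let $a_X \in M^G$ be equal to $y$ on $X$ and to $x$ elsewhere. We first show that $\supp(\Psi x, \Psi y) = K$. By compactness,
\[
\eta \defeq \min \{\theta^M(x,y,z,w) : d(z,w) \geq \delta\} > 0 ~.
\]
Let $Y$ be a nonempty clopen set. The elements $\Psi^{-1}a_Y$ and $\Psi^{-1}x$ are at distance $\delta$, and this distance is attained at some point of $K$. By \eqref{eq:max},
\[
\theta^{M^G}(\Psi x, \Psi y, a_Y, x) = \theta^{M^G}(x, y, \Psi^{-1}a_Y, \Psi^{-1}x) \geq \eta ~.
\]
Apply \eqref{eq:max} to the left-hand side. The maximum is attained in $Y$, since $a_Y = x$ outside $Y$. Thus the closed set
\[
\{p \in K : \theta^M((\Psi x)(p), (\Psi y)(p), y, x) \geq \eta\}
\]
meets every nonempty clopen set, and so it is equal to $K$. It follows that $\supp(\Psi x, \Psi y) = K$.

Now let $X$ be clopen. The sets $\supp(a_X,x) = X$ and $\supp(a_X,y)$ are disjoint. Hence the open sets $\supp(\Psi a_X, \Psi x)$ and $\supp(\Psi a_X, \Psi y)$ are disjoint, and they cover $K$ by the previous paragraph. Therefore $\Phi(X) \defeq \supp(\Psi a_X, \Psi x)$ is clopen. Using the preservation of disjointness again, we get, for all $a,b \in M^G$,
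\begin{equation}\label{eq:agree}
a = b \text{ on } X \iff \Psi a = \Psi b \text{ on } \Phi(X) ~.
\end{equation}
For clopen sets $X$ and $Y$, we have $X \subseteq Y$ if and only if any two elements which agree on $Y$ agree on $X$, as one sees by considering $a_Y$ and $y$. So \eqref{eq:agree} shows that $\Phi$ is an order embedding, and that the map obtained in the same way from $\Psi^{-1}$ is its inverse. Thus $\Phi$ is an automorphism.

Finally, by gluing, $d_X(a,b)$ is the least distance from $a$ to an element which agrees with $b$ on $X$. Since $\Psi$ is a surjective isometry, the conclusion follows from \eqref{eq:agree}.
\end{proof}

\begin{theorem}\label{thm:compact}
If $M$ is compact and disjunctive, then every automorphism of $M^F$ has a Borel lifting.
\end{theorem}

\begin{proof}
Let $\Psi$ be an automorphism of $M^F$, and let $\Phi$ be given by Lemma~\ref{lemma:coordinates}. By Corollary~\ref{cor:main}, $\Phi$ has a continuous lifting $\Theta$. For each $k$, fix a finite ordered set $N_k \subseteq M$ such that the open balls of radius $2^{-k}$ centred in $N_k$ cover $M$. For $c \in N_k$, fix a representative $(e^c_n)_{n<\omega}$ of $\Psi c$. Fix also a point $x \in M$.

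Let $a \in M^\omega$; we use the same letter for a sequence and for its class in $M^F$. For $c \in N_k$, put $X_{k,c} \defeq \{n : d(a_n,c) < 2^{-k}\}$. Define $b^k \in M^\omega$ by $b^k_n \defeq e^c_n$, where $c$ is the first element of $N_k$ such that $n \in \Theta(X_{k,c})$, and by $b^k_n \defeq x$ if there is no such $c$. The map $a \mapsto b^k$ is Borel.

The sets $X_{k,c}$, for $c \in N_k$, cover $\omega$, so the sets $\Theta(X_{k,c})$ cover $\omega$ modulo $\cI$. Hence for every ultrafilter $p \supseteq F$ there is $c \in N_k$ such that $\Theta(X_{k,c}) \in p$ and $b^k(p) = (\Psi c)(p)$. By the choice of $\Phi$,
\[
d\big((\Psi a)(p), (\Psi c)(p)\big) \leq d_{[X_{k,c}]}(a,c) \leq 2^{-k} ~.
\]
Therefore $d(b^k, \Psi a) \leq 2^{-k}$ in $M^F$, and in particular $d(b^k,b^{k+1}) < 2^{1-k}$.

Let $k(n)$ be the largest $k \leq n$ such that $d(b^i_n, b^{i+1}_n) \leq 2^{1-i}$ for every $i < k$, and put $b_n \defeq b^{k(n)}_n$. The map $a \mapsto b$ is Borel. For every $k$, the set $\{n : k(n) \geq k\}$ belongs to $F$, and on this set $d(b_n,b^k_n) \leq 2^{2-k}$. Hence $b$ represents $\Psi a$.
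\end{proof}

For noncompact structures, CH has its usual effect whatever the filter is. The proof is a standard back-and-forth argument. We carry it out modulo $\frechet$ without moving coordinates, so that it passes to every larger filter.

\begin{proposition}\label{prop:noncompact}
Assume CH. If $M$ is separable and not compact, then $M^G$ has $2^{\cont}$ automorphisms for every filter $G$.
\end{proposition}

\begin{proof}
For two families $a$ and $b$ of elements of $M^\omega$ with the same index set, write $a \approx b$ if $\phi^M(a_n) - \phi^M(b_n) \to 0$ as $n \to \infty$ for every formula $\phi$. Suppose that $a \approx b$ and that the index set is countable. Fix a uniformly dense sequence $(\phi_i(x,y))_{i<\omega}$ of formulas, where $x$ is indexed like $a$ and $y$ is a single variable.

First, for every $c \in M^\omega$ there is $e \in M^\omega$ such that $ac \approx be$. Indeed, fix $m \geq 1$. Choose a finite set $Q \subseteq \mathbb R^m$ such that every value of $(\phi^M_i)_{i<m}$ is within $1/m$ of a point of $Q$ in each coordinate. For $q \in Q$, consider the formula
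\[
\psi_q(x) \defeq \inf_y \max_{i<m} |\phi_i(x,y) - q_i| ~.
\]
For large $n$, we have $|\psi_q^M(a_n) - \psi_q^M(b_n)| < 1/m$ for all $q \in Q$. Applying this to a point $q$ within $1/m$ of $(\phi^M_i(a_n,c_n))_{i<m}$, we find $e_n$ such that $|\phi_i^M(a_n,c_n) - \phi_i^M(b_n,e_n)| \leq 3/m$ for every $i<m$. Letting $m$ tend to infinity slowly enough with $n$ gives $e$.

Second, $M$ contains an infinite $\epsilon$-separated set for some $\epsilon > 0$. By the pigeonhole principle, we can choose $c_n \neq c'_n$ in this set such that $|\phi^M_i(a_n,c_n) - \phi^M_i(a_n,c'_n)| \leq 2^{-n}$ for every $i \leq n$. Then $ac \approx ac'$. By the first point, there is $e$ such that both $ac \approx be$ and $ac' \approx be$.

By CH, we can enumerate $M^\omega$ in order type $\omega_1$. We build a binary tree of height $\omega_1$ of pairs $a \approx b$ of countable families, starting from the empty pair and taking unions at limit stages. At stage $\alpha + 1$, we use the first point twice so that the element of index $\alpha$ occurs on both sides, and then use the second point to split.

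Each branch gives two enumerations $a \approx b$ of $M^\omega$. As $G$ contains $\frechet$, atomic formulas have the same value in $M^G$ on corresponding tuples, so the branch induces an automorphism of $M^G$. For two distinct branches, the stage at which they split provides elements $c$ and $c'$ of $M^G$, at distance at least $\epsilon$, such that the first automorphism maps $c$ to $e$ and the second maps $c'$ to $e$. We thus obtain $2^{\aleph_1} = 2^{\cont}$ distinct automorphisms. There cannot be more, since $M^G$ has cardinality at most $\cont$.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
Assume CH, and let $M$ be separable and disjunctive. The following are equivalent:
\begin{enumerate}[(i)]
\item $M$ is compact;
\item every automorphism of $M^F$ has a Borel lifting;
\item $M^G$ has fewer than $2^{\cont}$ automorphisms for some filter $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
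(i) $\Longrightarrow$ (ii) is Theorem~\ref{thm:compact}, which does not use CH. For (ii) $\Longrightarrow$ (iii), take $G = F$ and note that there are only $\cont$ Borel maps $M^\omega \to M^\omega$. Finally, (iii) $\Longrightarrow$ (i) is Proposition~\ref{prop:noncompact}.
\end{proof}

Table~\ref{table:summary} compares these results with the case of $F_\sigma$ filters.

\begin{table}[h]
\centering
\begin{tabular}{|| l | l | l ||}
\hline
Structure & Filter & Automorphisms \\ [0.5ex]
\hline\hline
Two-element Boolean algebra & Any $F_\sigma$ filter & $2^{\cont}$ under CH \cite{JK} \\
\hline
Two-element Boolean algebra & $F$ & Continuous liftings, in ZFC \\
\hline
Compact and disjunctive & $F$ & Borel liftings, in ZFC \\
\hline
Separable and not compact & Any filter & $2^{\cont}$ under CH \\
\hline
\end{tabular}
\caption{Automorphisms of reduced powers}
\label{table:summary}
\end{table}

\end{document}
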